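\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\ds}{\,{\rm d}s}
\newcommand{\ep}{\varepsilon}
\newcommand{\Step}[1]{\medskip\noindent{\bf Step #1:}}
\newcommand{\Proof}{\noindent{\bf Proof.}\ }
\newcommand{\Qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Loss of uniqueness after blow-up for the full Navier-Stokes-Fourier system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier-Stokes-Fourier system for a perfect gas in a three-dimensional periodic box, without external forces or heat sources. We construct smooth positive transport coefficients, depending only on the temperature, and smooth initial data without vacuum, for which the strong solution blows up at one point and then splits into two different weak solutions. Both are classical away from that single point of space-time, and both satisfy the local balance of mass, momentum, energy, and entropy as equalities. In particular, uniqueness may end exactly at the life span of the strong solution.
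\end{abstract}

\section{Introduction}
\label{i}

For general large data, the equations of viscous fluids are known to be globally solvable only in classes of \emph{weak solutions}, see Leray \cite{LER} for incompressible fluids, Lions \cite{LI} for barotropic ones, and Feireisl and Novotn\'y \cite{FNbook} for the full Navier-Stokes-Fourier system. These classes are tied to the classical theory by the \emph{weak-strong uniqueness} property, due to Prodi \cite{PR} and Serrin \cite{SE} in the incompressible case, and to Feireisl and Novotn\'y \cite{FN} for the full system (see also \cite{BFN} for other equations of state). This property gives no information once the strong solution has ceased to exist. It was suggested in \cite{FN} that weak solutions are probably not unique, the two suspects being vacuum zones and concentrations of the entropy production. The underlying question is whether a \emph{smooth} initial state determines the future of an isolated viscous fluid.

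The goal of this paper is to show that, in general, it does not, and that this may happen in the absence of both vacuum and anomalous entropy production.

The density $\vr$, the velocity $\vu$, and the absolute temperature $\vt$ of the fluid satisfy
\begin{gather}
\partial_t \vr + \Div (\vr \vu) = 0, \label{i1}\\
\partial_t (\vr \vu) + \Div (\vr \vu \otimes \vu) + \Grad p = \Div \mathbb{S}, \label{i2}\\
\partial_t (\vr s) + \Div (\vr s \vu) + \Div \left( \frac{\vc{q}}{\vt} \right)
= \frac{1}{\vt} \left( \mathbb{S} : \Grad \vu - \frac{\vc{q} \cdot \Grad \vt}{\vt} \right), \label{i3}
\end{gather}
with the laws of Newton and Fourier,
\begin{equation} \label{i4}
\mathbb{S} = \mu \Big( \Grad \vu + \Grad^t \vu - \frac23 \Div \vu\, \mathbb{I} \Big) + \eta(\vt) \Div \vu\, \mathbb{I},
\qquad \vc{q} = - \kappa(\vt) \Grad \vt .
\end{equation}
The fluid is a \emph{perfect gas}: the pressure, internal energy, and entropy are
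\begin{equation} \label{i5}
p = \vr \vt, \quad e = c_v \vt, \quad s = c_v \log \vt - \log \vr, \qquad c_v > 0.
\end{equation}
For classical solutions, (\ref{i3}) may be replaced by either of the energy equations
\begin{gather}
\partial_t (\vr e) + \Div (\vr e \vu) + \Div \vc{q} = \mathbb{S} : \Grad \vu - p\, \Div \vu, \label{i6}\\
\partial_t \Big( \tfrac12 \vr |\vu|^2 + \vr e \Big) + \Div \Big[ \Big( \tfrac12 \vr |\vu|^2 + \vr e + p \Big) \vu + \vc{q} - \mathbb{S} \vu \Big] = 0. \label{i7}
\end{gather}

In a class enjoying weak-strong uniqueness, solutions with the same smooth data can separate only after a singularity has formed. This scenario is formulated for the incompressible system, for instance, in \cite{IJP}. Its two halves have been studied separately.
\begin{itemize}
\item \emph{Blow-up.} Imploding solutions of the barotropic Navier-Stokes system were constructed by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}, see also \cite{BCG}, \cite{CGSS}, and the preprint \cite{IMP} for the full system. Continuations past an implosion have been studied for the Euler system, see \cite{CCSV} and the references therein.
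\item \emph{Branching at the initial time.} Following the program of Jia and \v Sver\'ak \cite{JS}, non-unique Leray solutions were obtained with a singular force by Albritton, Bru\'e, and Colombo \cite{ABC}, and from singular data in \cite{HWY}, \cite{HQSZ}. For compressible fluids, see the preprints \cite{NU1}, \cite{NU2}. The latter starts from the rest state and therefore concerns a class without weak-strong uniqueness.
\end{itemize}
To the best of our knowledge, the complete scenario has not been realized before for an unforced system of Navier-Stokes type. It is known for geometric flows, where one shrinking self-similar solution may be continued by several expanding ones, see Ilmanen \cite{IL} and Angenent and Knopf \cite{AK}. We borrow this general scheme.

Our construction uses the scaling
\begin{equation} \label{i8}
\{ \vr, \vu, \vt \}(t,x) \mapsto \{ \lambda \vr, \vu, \vt \}(\lambda t, \lambda x).
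\end{equation}
It differs from the parabolic scaling behind the self-similar solutions of Germain, Iwabuchi, and L\'eger \cite{GI}, \cite{GIL}. Since it does not act on the temperature, it preserves the system for \emph{arbitrary} functions $\eta(\vt)$, $\kappa(\vt)$. We may therefore prescribe a self-similar flow with a monotone temperature profile, and read off $\eta$ and $\kappa$ from the equations. The difficulty is that two different flows must obey the \emph{same} constitutive law on the range of temperatures they share. The second flow contains a small cold core. The core expands faster than its surroundings, and the cooling caused by this expansion keeps it below all temperatures reached by the first flow.

The self-similar solutions have infinite energy and must be localized. Before the blow-up we use a finite codimension argument of the kind familiar from \cite{MRRS}, \cite{BCG}. After the blow-up we use a perturbation that vanishes to high order at the singular point, cf.\ the gluing in \cite{ABC2}. No information on the location of unstable eigenvalues and no computer assistance are needed.

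The paper is organized as follows. Section \ref{m} contains the main result. In Section \ref{s}, we construct one self-similar solution passing through a singularity. In Section \ref{t}, we obtain two such solutions with a common past. They are localized in Section \ref{l}. The scope of the result is discussed in Section \ref{c}.

\section{Main result}
\label{m}

We work on the flat torus $\Omega = (\R / 8 \mathbb{Z})^3$, so the fluid is isolated. The shear viscosity $\mu > 0$ is constant, and
\begin{equation} \label{m1}
\eta, \kappa \in C^\infty(0,\infty) \ \mbox{are strictly positive, and constant near } 0 \mbox{ and near } \infty.
\end{equation}

\subsection{Weak and classical solutions}

As in \cite{FNbook}, \cite{FN}, a \emph{weak solution} is a trio $\{\vr, \vu, \vt\}$ of finite energy, with $\vu, \vt \in L^2(0,T; W^{1,2}(\Omega))$, that attains the initial data and has the following properties:
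\begin{itemize}
\item equations (\ref{i1}), (\ref{i2}) hold in the sense of distributions;
\item equation (\ref{i3}) holds in the sense of distributions, with ``$\geq$'' in place of ``$=$'';
\item the total energy $\int_\Omega (\frac12 \vr |\vu|^2 + \vr e) \dx$ is constant in time.
\end{itemize}
A solution is \emph{classical} on a subset of $[0,T] \times \Omega$ if, on this set, $\vr$ and $\vt$ are positive, the functions $\vr$, $\vu$, $\vt$, their first derivatives, $\Grad^2 \vu$, and $\Grad^2 \vt$ are continuous, and (\ref{i1} - \ref{i3}) hold pointwise.

\subsection{Main result}

\begin{Theorem} \label{T1}
Let $c_v > 0$ and $\mu > 0$ be given. There exist functions $\eta$, $\kappa$ satisfying (\ref{m1}), initial data
\[
\vr_0,\ \vu_0,\ \vt_0 \in C^\infty(\Omega), \qquad \vr_0 > 0, \quad \vt_0 > 0,
\]
times $0 < T_* < T$, and two weak solutions $\{ \vr_i, \vu_i, \vt_i \}$, $i = 1,2$, of the system (\ref{i1} - \ref{i5}) in $(0,T) \times \Omega$ emanating from these data, such that:
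\begin{enumerate}
\item[(i)] The two solutions coincide for $t \leq T_*$, are of class $C^\infty$ for $t < T_*$, and are different at every time $t \in (T_*, T]$.
\item[(ii)] Both are classical on $([0,T] \times \Omega) \setminus \{ (T_*, 0) \}$. If $\zeta$ denotes the distance from the point $(T_*,0)$, then
\begin{equation} \label{m2}
C^{-1} \leq \zeta \vr_i \leq C, \quad C^{-1} \leq \vt_i \leq C, \quad
|\vu_i| + \zeta |\Grad \vu_i| + \zeta |\Grad \vt_i| \leq C.
\end{equation}
\item[(iii)] Both satisfy (\ref{i1}), (\ref{i2}), (\ref{i3}), (\ref{i6}), and (\ref{i7}) as equalities in the sense of distributions in $(0,T) \times \Omega$.
\end{enumerate}
\end{Theorem}

The monoatomic gas, $c_v = 3/2$, is included. We stress that $\eta$ and $\kappa$ are produced by the proof. The theorem is a counterexample for the Navier-Stokes-Fourier system with general temperature dependent coefficients, and not a statement about every choice of them.

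The system is invariant under multiplication of $\vr$, $\mu$, $\eta$, $\kappa$ by a common positive constant. It is therefore enough to prove the theorem for one value of $\mu$, which we take small. From now on, time is shifted so that the singularity occurs at $t = 0$.

\section{Self-similar solutions}
\label{s}

This section and the next one are devoted to the following result, in which $\zeta = (t^2 + |x|^2)^{1/2}$.

\begin{Proposition} \label{P1}
Let $c_v > 0$. There exist $\mu > 0$, functions $\eta, \kappa$ satisfying (\ref{m1}), and two different classical solutions $\{ \vr^i, \vu^i, \vt^i \}$ in $(\R \times \R^3) \setminus \{(0,0)\}$ that coincide for $t \leq 0$ and have the following properties:
\begin{enumerate}
\item[(a)] They are invariant under (\ref{i8}). The functions $\zeta \vr^i$, $\vu^i$, $\vt^i$ are bounded, and $\zeta \vr^i$, $\vt^i$ are bounded below away from zero.
\item[(b)] They are of class $C^\infty$ outside the half-line $\{ x = 0,\ t \geq 0 \}$. For $t > 0$, we have $\vr^i(t, \cdot) \in C^5(\R^3)$ and $\vu^i(t, \cdot), \vt^i(t, \cdot) \in C^6(\R^3)$.
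\item[(c)] For $t < 0$, the matrix $\Grad \vu^i$ is symmetric and $\Grad \vu^i \geq - \frac{1}{2|t|} \mathbb{I}$.
\end{enumerate}
\end{Proposition}

\subsection{Profile equations}

With $r = |x|$, we look for solutions in the form
\begin{equation} \label{s1}
\vr = \frac{D(z)}{r}, \quad \vu = U(z) \frac{x}{r}, \quad \vt = \Theta(z), \qquad z = \frac{t}{r} \in \R.
\end{equation}
The blow-up time corresponds to $z = 0$. The center $x = 0$ corresponds to $z = - \infty$ before the blow-up and to $z = + \infty$ after it. We set
\[
\nu = \tfrac43 \mu + \eta, \quad V = zU, \quad j = (1 - V) D, \quad m = 2U - zU',
\]
so that $\Div \vu = m/r$. For radial flows, $\Div \mathbb{S} = \Grad (\nu\, \Div \vu)$, and
\[
\mathbb{S} : \Grad \vu - p\, \Div \vu = (\nu\, \Div \vu - p) \Div \vu - 4 \mu r^{-2} \partial_r (r |\vu|^2).
\]
Hence (\ref{i1}), (\ref{i2}), (\ref{i6}) take the form
\begin{equation} \label{s2}
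j' = - \frac{2 j U}{1 - V}, \qquad (z \Phi)' = - j U', \qquad z^2 H' = Q + G,
\end{equation}
where
\begin{equation} \label{s3}
Q = \Phi m - 4 \mu U (U - 2 z U'), \qquad G = - c_v j \Theta',
\end{equation}
and
\begin{equation} \label{s4}
\Phi = \nu(\Theta) m - D \Theta, \qquad H = - \kappa(\Theta) \Theta'.
\end{equation}

The coefficients $\nu$, $\kappa$ appear only in (\ref{s4}). Given $U$ with $V < 1$, and $j(0) > 0$, the first two equations in (\ref{s2}) determine $j$, $D$,
\[
\Phi = - \frac1z \int_0^z j U' \ds, \qquad \mbox{and} \qquad \Lambda := - \frac{\Phi}{D}.
\]
If $\Theta$ is strictly decreasing, we may regard
\begin{equation} \label{s5}
\nu = \frac{D (\Theta - \Lambda)}{m}, \qquad \kappa = - \frac{H}{\Theta'}
\end{equation}
as the \emph{definition} of $\nu$ and $\kappa$ on the range of $\Theta$. The task is to make them smooth and positive.

We call a function \emph{regular at infinity} if, near each of $z = \pm \infty$, it is a smooth function of $z^{-2}$ up to $z^{-2} = 0$. If $|z| D$, $V$, $\Theta$ are regular at infinity, then (\ref{s1}) is smooth across $x = 0$ for $t \neq 0$. Our profiles will satisfy $V = 1/3$ for large $|z|$, meaning $\vu = x/(3t)$ near the center. In that region,
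\begin{equation} \label{s6}
|z| D \ \mbox{is constant}, \quad m = \frac1z, \quad
z \Phi, \ \Lambda, \ z^2 Q \ \mbox{are affine functions of} \ z^{-2}.
\end{equation}

\subsection{A reference profile}

\begin{Lemma} \label{L1}
There exist $\mu > 0$, smooth functions $\nu > \frac43 \mu$, $\kappa > 0$ on $(0,\infty)$, and a smooth solution of (\ref{s2} - \ref{s4}) on $\R$, with $D, \Theta > 0$ and $\Theta' < 0$, such that:
\begin{enumerate}
\item[(i)] $V = 1/3$ for $z \leq -1$ and for large $z$; moreover, $\sup_{\R} V < 1/2$ and $\inf_{z \leq 0} z^2 U' > - 1/2$;
\item[(ii)] $\Theta$ is regular at infinity, with non-zero derivatives with respect to $z^{-2}$ at $z = \pm \infty$;
\item[(iii)] $m$ has exactly one zero $z_0$, which is simple and lies in $(-1/2, 0)$; moreover, $H(\pm \infty) = 0$, and $z^2 Q$ has a positive limit at $- \infty$;
\item[(iv)] $0.71 < \Lambda(+\infty)/\Theta(+\infty) < 0.73$.
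\end{enumerate}
The ratio $\mu / \lim_{z \to + \infty} z D \Theta$ can be made arbitrarily small.
\end{Lemma}

\Proof We take $j(0) = 1$.

\Step{1} Let $\lambda = 1/20$. Choose a smooth non-increasing function $\omega$ on $\R$ and a smooth concave function $g$ on $[0,\infty)$ such that
\[
\omega(z) = \left\{ \begin{array}{ll} \lambda - z, & z \leq \lambda/4, \\ \lambda^2, & z \geq \lambda, \end{array} \right.
\qquad
g(y) = \left\{ \begin{array}{ll} y, & y \leq 1/4, \\ 1/3, & y \geq 1/2. \end{array} \right.
\]
Set $V_0 = g(z^2 \omega)$ and $U_0 = V_0/z$. The subscript $0$ marks quantities computed from $U_0$ with $\mu = 0$.

Since $0 \leq y g'(y) \leq g(y)$ and $z \omega' < \omega$, we have
\[
z m_0 = 3 V_0 - z V_0' > 0 \ \mbox{for}\ z \neq 0, \qquad m_0 = \lambda z \ \mbox{near}\ z = 0.
\]
For $z < 0$ we have $z V_0' \geq 0$, whence $z^2 U_0' = z V_0' - V_0 \geq -1/3$. We claim that
\begin{equation} \label{s7}
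\begin{gathered}
\Lambda_0(0) = \lambda, \quad \Lambda_0'(0) = -1, \quad \Lambda_0(+\infty) \leq 3 \lambda^2, \\
\Lambda_0 > \lambda \ \mbox{on}\ [-\infty, 0), \qquad 0 < \Lambda_0 < \lambda \ \mbox{on}\ (0, +\infty].
\end{gathered}
\end{equation}
Indeed, as $U_0(0) = 0$ and $j_0' = -2 D_0 U_0$, integration by parts gives
\[
\Lambda_0 = \frac{(1 - V_0) V_0}{z^2} + I, \qquad I = \frac{2}{z D_0} \int_0^z D_0 U_0^2 \ds \geq 0.
\]
This yields $\Lambda_0 = \omega + O(z^2)$ near zero, and the positivity of $\Lambda_0$.

Let $z < 0$. If $z^2 \omega \leq 1/4$, then $|z| < 1$ and $\omega < 1$, so $\Lambda_0 \geq \omega - z^2 \omega^2 > \lambda$. If $z^2 \omega \geq 1/4$ and $z \geq -1$, then $\Lambda_0 \geq 1/6$. If $z \leq -1$, then $V_0 = 1/3$, and (\ref{s6}) gives $\Lambda_0 \geq \frac29 z^{-2} + \frac19 (1 - z^{-2}) \geq \frac19$.

Let $z > 0$. Since $(z j_0)' = j_0 (1 - 3V_0)/(1 - V_0) \geq 0$ and $j_0 \leq D_0 \leq \frac32 j_0$, we get $I \leq 3 \int_0^z V_0^2 s^{-3} \ds$. For $z \leq \lambda$, this gives $\Lambda_0 \leq \lambda - z/4 + \frac32 \lambda^2 z^2 < \lambda$. For $z \geq \lambda$, it gives
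\[
\Lambda_0 \leq \lambda^2 + \tfrac32 \lambda^4 + 3 \int_0^\infty \min \Big\{ \lambda^4 s, \frac{1}{9 s^3} \Big\} \ds = 2 \lambda^2 + \tfrac32 \lambda^4 \leq 3 \lambda^2.
\]
Thus (\ref{s7}) holds. In particular, $Q_0 = - D_0 \Lambda_0 m_0$ has the sign of $-z$, its zero at the origin is simple, and $z^2 Q_0$ has non-zero limits at $\pm \infty$.

\Step{2} Fix $\chi_0 \in C_c^\infty(-1,1)$ equal to one near zero, and set
\[
U = U_0 + \ep \chi_0, \qquad Q_\ep = Q + \frac{\lambda \ep}{(1 + z^2)^2}, \qquad \ep > 0.
\]
As $\ep, \mu \to 0$, the functions $\Lambda$, $(1+z^2)^{1/2} m$, $(1 + z^2) Q_\ep$ converge to their counterparts from Step 1, uniformly on $\R$ and locally with all derivatives. Moreover,
\[
m(0) = 2 \ep > 0, \qquad Q_\ep(0) = - \lambda \ep - 4 \mu \ep^2 < 0.
\]
Hence, for small $\ep$ and $\mu$, property (i) holds, $m$ has a unique zero $z_0$, and $Q_\ep$ has a unique zero $z_1$. Both zeros are simple, negative, and tend to $0$. The function $Q_\ep$ is positive to the left of $z_1$ and negative to the right.

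\Step{3} Let $a > 0$ be small. It is fixed first, and then $\ep$, $\mu$ are taken small depending on $a$. We define $\Theta$ by
\begin{equation} \label{s8}
- c_v j \Theta' = G := \frac{\lambda \ep}{(1 + z^2)^2} - (\chi_1 + \chi_2) Q_\ep, \qquad \Theta(z_0) = \Lambda(z_0).
\end{equation}
Here $\chi_1 \in C_c^\infty(z_1, a)$ and $\chi_2 \in C_c^\infty(z_2, \infty)$ take values in $[0,1]$, $\chi_1 = 1$ near zero, and $z_2 > 1$ is so large that $\Lambda < 1.1 \Lambda(+\infty)$ on $[z_2, \infty)$. Clearly $G > 0$, and
\[
Q + G = (1 - \chi_1 - \chi_2) Q_\ep
\]
vanishes near $z = 0$.

By (\ref{s6}), $|Q_\ep|/j$ behaves like a positive multiple of $1/z$ at $+\infty$, and so is not integrable. Thus we can choose $\chi_2$ with
\[
\int_{\R} \frac{\chi_2 |Q_\ep|}{c_v j} \,{\rm d}z = \lambda - \frac{\Lambda(+\infty)}{0.72} > 0.
\]
Next, we choose $\chi_1$ so that
\begin{equation} \label{s9}
\int_{\R} \frac{Q + G}{z^2} \,{\rm d}z = 0.
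\end{equation}
To see that this is possible, note that the admissible $\chi_1$ form a convex set, and that $Q_\ep / z^2$ is negative and not integrable near zero. Hence the integral in (\ref{s9}) attains every value smaller than
\[
\int_{-\infty}^{z_1} \frac{Q_\ep}{z^2} \,{\rm d}z + \int_a^\infty \frac{(1 - \chi_2) Q_\ep}{z^2} \,{\rm d}z.
\]
For fixed $a$, the second term is bounded. The first one tends to $+\infty$ as $\ep, \mu \to 0$, by Fatou's lemma, since $Q_0$ has a simple zero at the origin.

Set $H(z) = \int_{-\infty}^z (Q + G) s^{-2} \ds$. This function increases up to $z_1$, is non-increasing afterwards, decreases strictly for large $z$, and tends to zero by (\ref{s9}). Thus $H > 0$.

\Step{4} Apart from the contribution of $\chi_2$, the function $\Theta'$ is small in $L^1 \cap L^\infty(\R)$ when $a$, $\ep$, $\mu$ are small. Therefore $\Theta$ is close to $\lambda$ on $(-\infty, z_2]$, and $\Theta(+\infty)$ is close to $\Lambda(+\infty)/0.72$. This gives (iv), and $\Theta > 1.3 \Lambda(+\infty)$ on $[z_2, \infty)$.

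By (\ref{s7}), we have $(\Theta - \Lambda)' \geq 1/2$ in a fixed neighborhood of zero. Outside this neighborhood, $\Theta - \Lambda$ has the sign of $m$ and stays away from zero. Since $\Theta - \Lambda$ vanishes at $z_0$, the function $\nu$ in (\ref{s5}) is smooth and bounded below by a positive constant independent of the small parameters. The limit of $z D \Theta$ at $+\infty$ is bounded below in the same way. In particular, $\nu > \frac43 \mu$ for small $\mu$.

By (\ref{s6}) and (\ref{s8}), the functions $\nu$, $|z|^3 H$, and $- |z|^3 \Theta'$ are regular at infinity, with positive limits. This proves (ii), and shows that $\nu$, $\kappa$ defined by (\ref{s5}) are smooth positive functions of the temperature on the \emph{closed} interval $[\Theta(+\infty), \Theta(-\infty)]$. We extend them smoothly to $(0,\infty)$. \Qed

\section{Two continuations}
\label{t}

We now keep $\mu$, $\nu$, $\kappa$ from Lemma \ref{L1} fixed, and view (\ref{s2} - \ref{s4}) for $z > 0$ as a system of five first order differential equations. The solution from Lemma \ref{L1} is called the \emph{reference solution}. The coefficients will be modified later, but only at temperatures that the solutions already constructed do not reach.

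\subsection{Behavior at the blow-up time}

Set $\vc{a} = (j, U, \Theta)$ and $\vc{b} = (U', \Theta')$. Substituting (\ref{s3}), (\ref{s4}) in (\ref{s2}), we obtain
\begin{equation} \label{t1}
\vc{a}' = f(z, \vc{a}, \vc{b}), \qquad
z^2 \vc{b}' = M(\vc{a}) \vc{b} + g_0(\vc{a}) + z g_1(z, \vc{a}, \vc{b}),
\end{equation}
where $f$, $g_0$, $g_1$ are smooth and $M = {\rm diag}(j/\nu, \, c_v j/\kappa)$ is positive definite. The vector $\vc{a}(0)$ describes the state of the fluid at $t = 0$.

\begin{Lemma} \label{L2}
Let $z_* > 0$. A solution whose data at $z_*$ are close to the reference data extends to a $C^\infty$ solution on $[0, z_*]$, with $(\vc{a}, \vc{b})$ uniformly close to the reference solution. The value $\vc{a}(0)$ is a $C^1$ function of the data. Every Taylor coefficient of the solution at $z = 0$ is a smooth function of $\vc{a}(0)$.
\end{Lemma}

\Proof We may assume that $z_*$ is small. The difference $(\delta \vc{a}, \delta \vc{b})$ of two solutions near the reference one satisfies
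\[
|\delta \vc{a}'| \leq C ( |\delta \vc{a}| + |\delta \vc{b}| ), \qquad
z^2 |\delta \vc{b}|' \geq c |\delta \vc{b}| - C |\delta \vc{a}|.
\]
Integrating towards $z = 0$, we get, with suprema over $[z, z_*]$,
\[
\sup |\delta \vc{b}| \leq |\delta \vc{b}(z_*)| + C \sup |\delta \vc{a}|, \qquad
\sup |\delta \vc{a}| \leq |\delta \vc{a}(z_*)| + C z_* \sup ( |\delta \vc{a}| + |\delta \vc{b}| ).
\]
This yields existence on $(0, z_*]$ and uniform closeness. The same bounds apply to the variational equation. Thus $\vc{a}(z)$ and its derivative with respect to the data converge uniformly as $z \to 0$.

If $\vc{b}, \dots, \vc{b}^{(n-1)}$ are bounded, then so is $\vc{a}^{(n)}$, and differentiation of (\ref{t1}) gives $z^2 \vc{b}^{(n+1)} = (M + O(z)) \vc{b}^{(n)} + O(1)$. By the same argument, $\vc{b}^{(n)}$ is bounded. Hence the solution is smooth up to $z = 0$. At $z = 0$, the differentiated equations determine $\vc{a}^{(n)}(0)$ and $M \vc{b}^{(n)}(0)$ recursively. \Qed

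\subsection{Behavior at the center}

For $z > 0$, we introduce $\xi = 1/z$, $\DD = \xi \frac{{\rm d}}{{\rm d} \xi}$, and
\[
R = zD, \quad d = zm, \quad F = z \Phi, \quad h = z^3 H, \quad l = h + FV - 4 \mu V^2.
\]
Equations (\ref{s2}), (\ref{s3}) become
\begin{equation} \label{t2}
\begin{gathered}
\DD V = d - 3V, \qquad \DD R = \frac{R (d - 1)}{1 - V}, \qquad \DD F = - \xi^2 R (1 - V)(d - 2V), \\
\DD (\xi^3 l) = \xi^3 \big( V \DD F - c_v R (1 - V) \DD \Theta \big),
\end{gathered}
\end{equation}
while (\ref{s4}) reads
\begin{equation} \label{t3}
\nu(\Theta) d = F + R \Theta, \qquad \kappa(\Theta) \DD \Theta = \xi^2 h.
\end{equation}
In terms of $\vc{y} = (X, \alpha, \beta, l)$, where $X = (F, \Theta)$, $\alpha = d - 1$, $\beta = V - 1/3$, this is a system of the form
\begin{equation} \label{t4}
\begin{gathered}
\DD X = \xi^2 f_1(\vc{y}), \qquad \DD \alpha = B(\vc{y}) \alpha + \xi^2 f_2(\vc{y}), \\
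\DD \beta = - 3 \beta + \alpha, \qquad \DD l = - 3 l + \xi^2 f_3(\vc{y}),
\end{gathered}
\end{equation}
with smooth $f_1, f_2, f_3$, and $B = R \Theta / (\nu (1 - V))$.

For the reference solution, $\alpha = \beta = 0$ near $\xi = 0$, and $l(0) = 0$. By Lemma \ref{L1} (iv),
\begin{equation} \label{t5}
0.71 < \frac{-F}{R \Theta} < 0.73, \qquad 5 < B = \frac32 \, \frac{R \Theta}{F + R \Theta} < 6 \qquad \mbox{at}\ \xi = 0.
\end{equation}
Set $\beta_* = 0.17$. We fix a thin convex compact neighborhood $K$ of the segment $\{ X = X(0),\ \alpha = l = 0,\ 0 \leq \beta \leq \beta_* \}$, on which $R > 0$, $h > 0$, and $B > 5$.

\begin{Lemma} \label{L3}
Let $\xi_1 > 0$ be small enough. Let $\vc{P}$ range over a small neighborhood of the reference value of $(X, \alpha)(\xi_1)$, and let $\xi_0 > 0$ be small. System (\ref{t4}) has unique solutions with values in $K$,
\[
\vc{y}^0 \ \mbox{on}\ (0, \xi_1], \qquad \vc{y}^{\xi_0} \ \mbox{on}\ [\xi_0, \xi_1],
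\]
such that $(X, \alpha)(\xi_1) = \vc{P}$ for both, and $(\beta, l)(\xi_0) = (\beta_*, - \xi_0)$ for the second one. In the supremum norm, $\vc{y}^0$ is a $C^1$ function of $\vc{P}$, and $\vc{y}^{\xi_0}$ is continuous in $\vc{P}$. Uniformly in $\vc{P}$ and $\xi_0$,
\begin{equation} \label{t6}
\alpha = O(\xi^2), \quad \beta = \beta_* \Big( \frac{\xi_0}{\xi} \Big)^3 + O(\xi^2), \quad
l = - \xi_0 \Big( \frac{\xi_0}{\xi} \Big)^3 + O(\xi^2),
\end{equation}
where $\xi_0 = 0$ is allowed, and
\begin{equation} \label{t7}
| \vc{y}^{\xi_0} - \vc{y}^0 | \leq C (\xi_0/\xi)^3.
\end{equation}
Finally, the flow corresponding to $\vc{y}^0$ has the regularity stated in Proposition \ref{P1} (b) for $t > 0$.
\end{Lemma}

\Proof Write $\vc{P} = (X_1, \alpha_1)$, where we may assume $|\alpha_1| \leq \xi_1^2$. Given a continuous function $\vc{y}$ with values in $K$, define a new one by
\begin{align*}
\hat X &= X_1 - \int_\xi^{\xi_1} s f_1(\vc{y}) \ds, &
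\DD \hat\alpha &= B(\vc{y}) \hat\alpha + \xi^2 f_2(\vc{y}), \quad \hat\alpha(\xi_1) = \alpha_1, \\
\hat\beta &= \beta_* \frac{\xi_0^3}{\xi^3} + \frac{1}{\xi^3} \int_{\xi_0}^\xi s^2 \hat\alpha \ds, &
\hat l &= - \frac{\xi_0^4}{\xi^3} + \frac{1}{\xi^3} \int_{\xi_0}^\xi s^4 f_3(\vc{y}) \ds.
\end{align*}
As $B > 5$, we have $\hat\alpha = O(\xi^2)$. So the new function satisfies (\ref{t6}) and takes values in $K$. For two inputs with difference $\delta \vc{y}$,
\[
|\delta \hat\alpha(\xi)| \leq C \int_\xi^{\xi_1} (\xi/s)^5 s\, |\delta \vc{y}(s)| \ds.
\]
It follows that the map has Lipschitz constant $C \xi_1^2$ in each of the norms $\sup |\vc{y}|$ and $\sup \xi^3 |\vc{y}|$. It is of class $C^1$ in the first norm, since each differentiation produces only a factor $\log (s/\xi)$ next to the kernel $(\xi/s)^5$. The contraction principle gives existence, uniqueness, and the dependence on $\vc{P}$. On $[\xi_0, \xi_1]$, the function $\vc{y}^0$ is a fixed point of the same map, with $(\beta_*, -\xi_0)$ replaced by its own values at $\xi_0$. The contraction in the second norm gives (\ref{t7}).

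It remains to examine $\vc{y}^0$ at the origin, where $\vc{y}^0(\xi) - \vc{y}^0(0) = O(\xi^2)$. The linearization $\mathbb{M}$ of (\ref{t4}) at $\vc{y}^0(0)$, $\xi = 0$ has the eigenvalues $0, 0, -3, -3$, and $B_0 \in (5,6)$. As $2$ and $4$ are not among them, there is an even polynomial of degree at most four, with value $\vc{y}^0(0)$ at zero, that solves (\ref{t4}) up to $O(\xi^6)$. Its difference $Z = O(\xi^2)$ from $\vc{y}^0$ satisfies
\[
\DD Z = (\mathbb{M} + O(\xi^2)) Z + O(\xi^6).
\]
Two applications of the variation of constants formula give $Z = O(\xi^\gamma)$ for any $\gamma \in (5, B_0)$. Differentiating the equation, we get $\DD^n Z = O(\xi^\gamma)$ for all $n$. Hence $x \mapsto \vc{y}^0(|x|)$ belongs to $C^5$. At $t = 1$, we have $\vr = R$, $\vu = V x$, and $\Grad \vt = (h/\kappa) x$. The factor $x$ gains one derivative, which proves the claim. \Qed

By Lemma \ref{L2}, the solutions $\vc{y}^0$, $\vc{y}^{\xi_0}$ extend up to $z = 0$. Their temperatures are strictly increasing in $\xi$: for $\xi \leq \xi_1$ because $h > 0$ on $K$, and for $\xi \geq \xi_1$ by closeness to the reference solution. Denote their states $\vc{a}(0)$ by $\Psi(\vc{P})$ and $\Psi_{\xi_0}(\vc{P})$, respectively. These are maps from an open subset of $\R^3$ to $\R^3$. The first is of class $C^1$, the second is continuous, and, by (\ref{t7}),
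\begin{equation} \label{t8}
| \Psi_{\xi_0} - \Psi | \leq C \xi_0^3.
\end{equation}

\subsection{Two solutions with the same state at the blow-up time}

We claim that, after a modification of $\nu$ and $\kappa$ at low temperatures, there are two different solutions for $z \geq 0$ with the following properties:
\begin{itemize}
\item they have the same value $\vc{a}(0)$, which is as close as we wish to the reference one;
\item their temperatures do not exceed $\Theta(0)$, and $\nu$, $\kappa$ are unchanged near $\Theta(0)$;
\item they satisfy (a) and (b) of Proposition \ref{P1} for $t \geq 0$.
\end{itemize}

Fix an arbitrarily small neighborhood of the reference value of $\vc{P}$. Suppose first that the differential of $\Psi$ is singular throughout this neighborhood. Near a point where its rank is maximal, the rank is constant and smaller than three. By the rank theorem, $\Psi$ is constant along a curve. Any two points of this curve prove the claim.

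Otherwise, the differential of $\Psi$ is invertible at some point $\vc{P}_1$ of the neighborhood. The first solution is $\vc{y}^0(\vc{P}_1)$. We denote its values at the center by $R_c$, $\Theta_c$, $F_c$. They satisfy (\ref{t5}), and $\Theta_c$ is its lowest temperature. We construct the second solution in three steps, in which $o(1)$ refers to $\xi_0 \to 0$.

\Step{1} By (\ref{t8}), the continuous map
\[
\vc{P} \mapsto \Psi^{-1} \big( \Psi(\vc{P}_1) + \Psi(\vc{P}) - \Psi_{\xi_0}(\vc{P}) \big)
\]
sends a ball with center $\vc{P}_1$ and radius $C \xi_0^3$ into itself. Brouwer's theorem yields $\vc{P}_2 = \vc{P}_1 + O(\xi_0^3)$ such that
\[
\Psi_{\xi_0}(\vc{P}_2) = \Psi(\vc{P}_1).
\]
From now on, $V, R, F, \Theta, \dots$ refer to the solution $\vc{y}^{\xi_0}(\vc{P}_2)$, and $y = \xi/\xi_0$.

We show that this solution gets colder than $\Theta_c$. The temperature $\Theta^0$ of $\vc{y}^0(\vc{P}_2)$ satisfies $\Theta^0(0) = \Theta_c + O(\xi_0^3)$. Hence, for fixed $y$,
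\[
\kappa(\Theta_c) \frac{\Theta^0(y \xi_0) - \Theta_c}{\xi_0^2} \to \frac{y^2}{2} \Big( \frac{|F_c|}{3} + \frac{4 \mu}{9} \Big).
\]
On the other hand, $\Theta$ and $\Theta^0$ agree at $\xi_1$, so
\[
\frac{(\Theta - \Theta^0)(y \xi_0)}{\xi_0^2}
= - \int_y^{\xi_1/\xi_0} s \left[ \frac{h}{\kappa(\Theta)} - \frac{h^0}{\kappa(\Theta^0)} \right] (s \xi_0) \ds .
\]
By (\ref{t7}), the bracket is bounded by $C s^{-3}$. By (\ref{t6}) and $h = l - FV + 4 \mu V^2$, it converges pointwise to
\[
\frac{ (|F_c| + \frac83 \mu) \beta_* s^{-3} + 4 \mu \beta_*^2 s^{-6} }{\kappa(\Theta_c)}.
\]
Consequently,
\[
\lim_{\xi_0 \to 0} \kappa(\Theta_c) \frac{\Theta(y \xi_0) - \Theta_c}{\xi_0^2}
\leq \Big( |F_c| + \frac83 \mu \Big) \Big( \frac{y^2}{6} - \frac{\beta_*}{y} \Big).
\]
For $y_* = 1.005$, we have $y_*^3 < 1.02 = 6 \beta_*$. Thus, for small $\xi_0$,
\begin{equation} \label{t9}
\Theta(\xi_*) < \Theta_c, \qquad \mbox{where}\ \xi_* = y_* \xi_0.
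\end{equation}
We keep this solution for $\xi \geq \xi_*$. For $\xi < \xi_*$, we replace it by a core in which we are free to choose $\nu$ and $\kappa$.

\Step{2} Fix a smooth non-decreasing function $\chi(y)$ that vanishes near $(-\infty, 1]$ and equals one near $[y_*, \infty)$. On $[0, \xi_*]$, set
\[
\tilde V = \tfrac13 + \chi \beta, \qquad \tilde d = 3 \tilde V + \DD \tilde V = 1 + \chi \alpha + \beta \DD \chi .
\]
By (\ref{t6}), we have $0 \leq \chi \beta \leq \beta_* + o(1)$ and $1/2 \leq \tilde d \leq C_0$, with an absolute constant $C_0$. Let $\tilde R$, $\tilde F$ solve the second and third equations in (\ref{t2}), with the values $R(\xi_*)$, $F(\xi_*)$ at $\xi_*$. Since
\[
\DD \log \big( \tilde R (1 - \tilde V) \big) = \frac{3 \chi \beta}{1 - \tilde V},
\]
the function $\tilde R$ is bounded independently of $\xi_0$, and
\begin{equation} \label{t10}
\tilde R \geq R_c \, \frac{\frac23 - \beta_*}{\frac23} \exp \left( - \frac{3 \beta_* \log y_*}{\frac23 - \beta_*} \right) - o(1) \geq 0.74\, R_c .
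\end{equation}
Moreover, $\DD \tilde F = O(\xi^2)$ and $\tilde F = F_c + o(1)$.

\Step{3} Fix a non-zero function $\phi \geq 0$ in $C_c^\infty(1/2, 1)$, and define $\tilde \Theta$ by
\[
\DD \tilde \Theta = \chi \DD \Theta + (1 - \chi) \xi^2 + k \phi(y), \qquad \tilde\Theta(\xi_*) = \Theta(\xi_*),
\]
with a constant $k$ to be chosen. Let $\tilde l$ be the bounded solution of the last equation in (\ref{t2}). Then $\tilde l(\xi_*) = - C_1 k + O(\xi_0^2)$, where $C_1$ lies between two positive constants independent of $\xi_0$. By (\ref{t6}), $l(\xi_*) = - y_*^{-3} \xi_0 + O(\xi_0^2)$. Hence $\tilde l(\xi_*) = l(\xi_*)$ for a suitable \emph{positive} $k = O(\xi_0)$.

With this choice, $\tilde \Theta$ is strictly increasing, $\tilde \Theta = \Theta_c + o(1)$, and $\tilde l = o(1)$. In accordance with (\ref{t3}), we put
\[
\tilde \nu = \frac{\tilde F + \tilde R \tilde \Theta}{\tilde d}, \qquad
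\tilde \kappa = \frac{\xi^2 (\tilde l - \tilde F \tilde V + 4 \mu \tilde V^2)}{\DD \tilde \Theta}.
\]
Then $\tilde \kappa > 0$. By (\ref{t5}) and (\ref{t10}),
\[
\tilde \nu \geq \frac{R_c \Theta_c}{200\, C_0} > \frac43 \mu,
\]
provided $\mu$ was taken small enough in Lemma \ref{L1}.

Near $\xi_*$, all quantities with a tilde agree with those without it. Near $\xi = 0$, the functions $\tilde V$, $\tilde R$ are constant, $\tilde F$, $\tilde l$ are affine in $\xi^2$, and $\tilde \Theta = \tilde \Theta(0) + \xi^2/2$. Therefore $\tilde \nu$, $\tilde \kappa$ are smooth functions of the temperature on $[\tilde\Theta(0), \Theta(\xi_*)]$, and they coincide with $\nu$, $\kappa$ near the right endpoint.

We redefine $\nu$, $\kappa$ accordingly below the temperature $\Theta(\xi_*)$. By monotonicity and (\ref{t9}), this affects neither the part $\xi \geq \xi_*$ of the second solution nor the first solution. The second solution is smooth across the center, and it differs from the first one since $\tilde \Theta(0) < \Theta_c$. The claim is proved.

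\subsection{The common past}

By Lemma \ref{L2}, the two solutions have the same Taylor series at $z = 0$. Any given finite number of its coefficients can be made as close as we wish to the reference ones. In this subsection, $U$, $\Theta$ denote again the reference solution.

By Borel's lemma, there are smooth functions $\hat U$, $\hat \Theta$ on $(-\infty, 0]$ with this Taylor series at zero, such that $\hat U - U$ and $\hat \Theta - \Theta$ are supported in $(-1, 0]$ and are small in $C^5$. Compute $\hat j$, $\hat \Phi$, $\hat \Lambda$, $\hat Q$, $\hat G$ from (\ref{s2}), (\ref{s3}), starting from the common value of $j(0)$. These functions have the same Taylor series at zero as their counterparts for $z > 0$. In particular, $\hat Q + \hat G$ vanishes to second order, and
\[
\hat H(z) = - \kappa(\hat\Theta(0)) \hat \Theta'(0) + \int_0^z \frac{\hat Q + \hat G}{s^2} \ds
\]
is smooth and uniformly close to $H$. The function $\hat m$ has a unique zero $\hat z_0$, which is simple and close to $z_0$.

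We need two more conditions,
\begin{equation} \label{t11}
\hat \Theta(\hat z_0) = \hat \Lambda(\hat z_0), \qquad \hat H(- \infty) = 0.
\end{equation}
Both hold for the reference solution. Keeping $\hat\Theta(0)$ fixed, we add $c_1 \phi_1 + c_2 \phi_2$ to $\hat \Theta'$, where $\phi_1 \in C_c^\infty(z_0/2, 0)$ and $\phi_2 \in C_c^\infty(-1, 2 z_0)$ are fixed, non-negative, and non-zero. Then (\ref{t11}) is a triangular linear system for $c_1$, $c_2$, with diagonal entries bounded away from zero and a small right-hand side. So it has a small solution.

We now have $\hat \Theta' < 0$ and $\hat H > 0$. On compact sets this follows from closeness to the reference solution, and near $-\infty$ from Lemma \ref{L1} (ii), (iii), and (\ref{t11}). By the first condition in (\ref{t11}), the function $\hat \nu$ given by (\ref{s5}) is smooth and uniformly close to $\nu(\Theta)$. Regularity at $z = - \infty$ follows from (\ref{s6}) as before.

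Thus (\ref{s5}) defines new coefficients $\nu > \frac43 \mu$, $\kappa > 0$ on $[\hat\Theta(0), \hat\Theta(-\infty)]$. They join the old ones smoothly at $\hat \Theta(0)$, because all Taylor series agree and $\hat\Theta'(0) \neq 0$. The two solutions for $z > 0$ do not reach temperatures above $\hat\Theta(0)$, so they are not affected. We extend $\eta = \nu - \frac43 \mu$ and $\kappa$ beyond the temperatures in use so that (\ref{m1}) holds.

Finally, for $t < 0$, the eigenvalues of $\Grad \vu$ are $z^2 \hat U'/|t|$ and $- z \hat U/|t|$. Property (c) follows from Lemma \ref{L1} (i). We have proved Proposition \ref{P1}.

\section{Solutions of finite energy}
\label{l}

We use the classical local theory for symmetric hyperbolic-parabolic systems, see \cite{VH}, \cite{KA}, in the following form. Let $k \geq 4$. Data with $(\log \vr, \vu, \log \vt) \in W^{k,2}(\Omega)$ generate a unique local solution, which is continuous in time with values in this space, and such that $\vu, \vt \in L^2(W^{k+1,2})$. It can be continued as long as the $W^{k,2}$-norm of $(\log \vr, \vu, \log \vt)$ remains bounded. For $C^\infty$ data it is of class $C^\infty$, and it depends continuously on such data.

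\subsection{Preliminaries, notation}

Let $r$ be a function on $\Omega$, smooth outside the origin, such that $r = |x|$ for $|x| \leq 3$ and $r \geq 3$ elsewhere. Set $\zeta = (t^2 + r^2)^{1/2}$. Take $\chi \in C_c^\infty(\{ r < 3 \})$, with $0 \leq \chi \leq 1$ and $\chi = 1$ for $r \leq 2$. For $|t| \leq 1$ and $i = 1,2$, define the \emph{background}
\[
\{ \Ov\vr, \Ov\vu, \Ov\vt \} = \chi \{ \vr^i, \vu^i, \vt^i \} + (1 - \chi) \{ 1, 0, 1 \}.
\]
It does not depend on $i$ for $t \leq 0$. We have $1/\Ov\vr \approx \zeta$, and derivatives of order $n$ of $\zeta \Ov\vr$, $\Ov\vu$, $\Ov\vt$ are $O(\zeta^{-n})$. This holds for all $n$ if $t \leq 0$, and up to the orders given in Proposition \ref{P1} (b) if $t > 0$.

We look for an exact solution in terms of
\[
Y = (\varphi, w), \qquad \varphi = \log (\vr / \Ov\vr), \qquad w = (\vc{v}, \theta) = (\vu - \Ov\vu, \vt - \Ov\vt).
\]
Equations (\ref{i1}), (\ref{i2}), (\ref{i6}) are equivalent to
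\begin{equation} \label{l1}
\partial_t Y = \mathcal{L} Y + \mathcal{N}(Y) + f.
\end{equation}
The residual $f$ is supported in $\{ 2 \leq r \leq 3 \}$ and is bounded with all its derivatives. With
\[
\mathbb{A}(\vt) w = \Big( \mu \Delta \vc{v} + \big( \tfrac{\mu}{3} + \eta(\vt) \big) \Grad \Div \vc{v}, \ \tfrac{\kappa(\vt)}{c_v} \Delta \theta \Big),
\]
the linear and nonlinear parts read
\begin{align*}
\mathcal{L} Y &= - \Ov\vu \cdot \Grad Y + \left( \begin{array}{c} - \Div \vc{v} - \vc{v} \cdot \Grad \log \Ov\vr \\
\Ov\vr^{-1} \mathbb{A}(\Ov\vt) w - (\Ov\vt \Grad \varphi, 0) + \mathbb{B} \Grad w + \zeta^{-1} \mathbb{C} Y \end{array} \right), \\
\mathcal{N}(Y) &= - \vc{v} \cdot \Grad Y + \left( \begin{array}{c} 0 \\
\big( \vr^{-1} \mathbb{A}(\vt) - \Ov\vr^{-1} \mathbb{A}(\Ov\vt) \big) w + \zeta^{-1} \mathcal{G}(t, x, Y, \zeta \Grad Y) \end{array} \right).
\end{align*}
Here $\mathcal{G}$ is smooth in its last two arguments and vanishes to second order when they are zero. The dependence of $\mathbb{B}$, $\mathbb{C}$, $\mathcal{G}$ on $(t,x)$ is through smooth functions of
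\[
\zeta \Ov\vr, \quad \Ov\vt, \quad \zeta \Grad (\log \Ov\vr, \Ov\vu, \Ov\vt), \quad \zeta^2 \Grad^2 (\Ov\vu, \Ov\vt).
\]
Their $x$-derivatives of order $n$ are therefore $O(\zeta^{-n})$, for all $n$ if $t \leq 0$, and for $n \leq 4$ if $t > 0$.

\subsection{Weighted energy estimates}

For integers $k \geq 4$, $N \geq 6$, and for $0 < \ep < 1$, we introduce
\[
\sigma = (t^2 + \ep^2 r^2)^{1/2}, \qquad \omega_n = \Big( \sigma + \frac{t}{2} \Big)^{-2N} \sigma^{2n - 3},
\qquad \mathfrak{e} = \sum_{n=0}^k \omega_n |\Grad^n Y|^2,
\]
and
\[
E = E_{k,N} = \int \mathfrak{e} \dx, \qquad
\mathcal{D} = \int \frac{\mathfrak{e}}{\sigma} \dx + \sum_{n=0}^k \int \zeta \omega_n |\Grad^{n+1} w|^2 \dx .
\]
The scalar product associated with $E$ is denoted by $\langle \cdot, \cdot \rangle$. Note that $\ep \zeta \leq \sigma \leq \zeta$. We write $B_L$ for the ball of radius $L = 4/\ep$ centered at the origin.

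\begin{Lemma} \label{L4}
Let $\partial_t Y = \mathcal{L} Y + g$.
\begin{enumerate}
\item[(i)] Let $k = 4$. If $N$ is large enough and $\ep \leq \ep(N)$, then for $t > 0$,
\begin{equation} \label{l2}
\frac{{\rm d} E}{{\rm d} t} + c \mathcal{D} \leq 2 \langle g, Y \rangle, \qquad \partial_t \omega_n \leq 0.
\end{equation}
\item[(ii)] Let $N \geq 6$. If $k \geq k(N)$ and $\ep \leq \ep(k,N)$, then for $-1/L \leq t < 0$,
\begin{equation} \label{l3}
\frac{{\rm d} E}{{\rm d} t} + c \mathcal{D} \leq 2 \langle g, Y \rangle + C |t|^{-2N-1} \| Y(t, |t| \, \cdot) \|^2_{L^2(B_L)}.
\end{equation}
This also holds on $\R^3$, for all $t < 0$, with $r = |x|$ and the exact self-similar background.
\end{enumerate}
\end{Lemma}

\Proof We may omit $g$. Below, $C_0$ is independent of $k$, $N$, $\ep$, and the other constants depend only on their subscripts.

\Step{1} Let $n \leq k$ and $\mathcal{R}_n = \sum_{q < n} \zeta^{q-n-1} |\Grad^q Y| + \zeta^{-1} |\Grad^n w|$. Differentiating the equations, we get
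\begin{align*}
(\partial_t + \Ov\vu \cdot \Grad) \Grad^n \varphi &= - \mathcal{S}_n \Grad^n \varphi - \Grad^n \Div \vc{v} + O_k(\mathcal{R}_n), \\
(\partial_t + \Ov\vu \cdot \Grad) \Grad^n w &= \Ov\vr^{-1} \mathbb{A}(\Ov\vt) \Grad^n w - (\Ov\vt \Grad \Grad^n \varphi, 0) \\
& \quad + O_k \big( |\Grad^{n+1} w| + \zeta^{-1} |\Grad^n \varphi| + \mathcal{R}_n \big).
\end{align*}
Here $\mathcal{S}_n$ is the sum of the actions of $\Grad \Ov\vu$ on each of the $n$ indices. Thus $- \mathcal{S}_n \leq n \lambda$ as a quadratic form, where $\lambda \leq C_0/\zeta$ is the negative part of the least eigenvalue of the symmetric part of $\Grad \Ov\vu$.

Multiply by $2 \omega_n \Grad^n Y$, and integrate by parts in the transport terms, the diffusion term, and the term with $\Grad \Grad^n \varphi$. The diffusion term controls $c \int \zeta \omega_n |\Grad^{n+1} w|^2 \dx$, with $c$ independent of $k$, $N$, $\ep$. We absorb in it all other occurrences of $\Grad^{n+1} w$. The only products of $\Grad^n \varphi$ with $\Grad^{n+1} w$ are multiples of $\Grad^n \varphi \cdot \Grad^n \Div \vc{v}$, whose coefficients do not depend on $n$. In the remaining mixed products, we use Young's inequality with the large constant put on the factor other than $\Grad^k \varphi$. Finally,
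\[
|\Grad \log \omega_n| + \zeta |\Grad \log \omega_n|^2 \leq C_{k,N} \frac{\ep}{\sigma},
\qquad \omega_n \leq \zeta^{2(n-q)} \omega_q \ \mbox{for}\ q \leq n.
\]
Writing $\mathfrak{e}' = \mathfrak{e} - \omega_k |\Grad^k \varphi|^2$, we arrive at
\begin{multline} \label{l4}
\frac{{\rm d} E}{{\rm d} t} + c \sum_{n=0}^k \int \zeta \omega_n |\Grad^{n+1} w|^2 \dx
\leq \sum_{n=0}^k \int \partial_t \omega_n |\Grad^n Y|^2 \dx \\
+ \int \left[ \Big( 2 k \lambda + \frac{C_0}{\zeta} \Big) \omega_k |\Grad^k \varphi|^2 + \frac{C_k}{\zeta} \mathfrak{e}' + C_{k,N} \frac{\ep}{\sigma} \mathfrak{e} \right] \dx .
\end{multline}
We take $\ep$ so small that $C_{k,N} \ep \leq 1$, and note that
\begin{equation} \label{l5}
\partial_t \log \omega_n = - 2N \, \frac{t/\sigma + 1/2}{\sigma + t/2} + (2n - 3) \frac{t}{\sigma^2}.
\end{equation}

\Step{2} For $t \geq 0$, the expression (\ref{l5}) is at most $(- \frac23 N + 2k)/\sigma$. The square bracket in (\ref{l4}) is at most $(C_k + 1) \mathfrak{e}/\sigma$, after enlarging $C_k$. For $k = 4$ and large $N$, this proves (i).

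\Step{3} Where $- \sigma/4 \leq t < 0$, the expression (\ref{l5}) is at most $(- \frac12 N + \frac34)/\sigma \leq - \frac94 \sigma^{-1}$. In this region, $1/\zeta \leq 2 \ep/\sigma$. So the total integrand on the right-hand side of (\ref{l4}) is at most $- \mathfrak{e}/\sigma$ for small $\ep$.

\Step{4} The remaining region, $t < - \sigma/4$, is contained in $\{ r \leq L |t| \}$. There the background is self-similar, and
\[
\partial_t \log \omega_n \leq \frac{2N}{\sigma} - (2n - 3) \frac{|t|}{\sigma^2}.
\]
We claim that $\lambda \leq \frac34 |t| / \sigma^2$ for small $\ep$. If $r \leq |t|/\sqrt\ep$, then $\sigma^2 \leq (1 + \ep) t^2$, and the claim follows from Proposition \ref{P1} (c). Otherwise, $\lambda \leq C_0 \sqrt\ep / |t| \leq 16\, C_0 \sqrt\ep\, |t|/\sigma^2$.

Hence the total coefficient of $\omega_k |\Grad^k \varphi|^2$ in (\ref{l4}) is at most
\[
\frac{1}{\sigma} \Big( 2N + C_0 + 1 - \frac14 \Big( \frac{k}{2} - 3 \Big) \Big) \leq - \frac{1}{\sigma}
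\]
for $k \geq k(N)$. Altogether,
\[
\frac{{\rm d} E}{{\rm d} t} + c \mathcal{D} \leq \frac{C}{|t|} \int_{ \{ r \leq L|t| \} } \mathfrak{e}' \dx .
\]
On this ball, $\sigma \approx \zeta \approx |t|$. After rescaling to $B_L$, the right-hand side involves the $W^{k-1,2}$-norm of $\varphi$ and the $W^{k,2}$-norm of $w$, while $\mathcal{D}$ controls one more derivative of each. Interpolation with $L^2(B_L)$ yields (\ref{l3}). \Qed

We now fix $N$ as in (i), for both backgrounds. Next, we fix $k \geq 6$ so that (ii) applies to both pairs $(k, N)$ and $(k-2, N+1)$. Finally, we fix $\ep$ small enough for all three estimates. From now on, the constants may depend on these parameters, and
\[
E = E_{k,N} \ \mbox{for}\ t < 0, \qquad E = E_{4,N} \ \mbox{for}\ t \geq 0.
\]

To handle the nonlinear terms, let $q \in \{4, k\}$ be the order of $E$. At each time, cover $\Omega$ with bounded overlap by balls whose radii are a small fixed multiple of the value of $\zeta$ at their centers. Let $\| \cdot \|_n$ denote the $W^{n,2}$-norm on such a ball, rescaled to unit size. Then
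\[
E \approx \sum_{\rm balls} \zeta^{-2N} \| Y \|_q^2, \qquad
\mathcal{D} \approx \sum_{\rm balls} \zeta^{-2N-1} \big( \| \varphi \|_q^2 + \| w \|_{q+1}^2 \big).
\]
In particular,
\begin{equation} \label{l6}
|Y| + \zeta |\Grad Y| + \zeta^2 |\Grad^2 Y| \leq C \zeta^N E^{1/2}.
\end{equation}
Suppose that $E$ is small, and let $\mathcal{N}_w$ be the $w$-component of $\mathcal{N}$. As $W^{n,2}$ is an algebra for $n \geq 2$,
\begin{equation} \label{l7}
\| \zeta \mathcal{N}_w \|_{q-1} \leq C \| Y \|_q \big( \| \varphi \|_q + \| w \|_{q+1} \big), \qquad
\| \zeta \mathcal{N} \|_{q-2} \leq C \| Y \|_q^2 .
\end{equation}
In $\langle \mathcal{N}(Y), Y \rangle$, we move one derivative from $\mathcal{N}_w$ to $w$, and we treat $\vc{v} \cdot \Grad \varphi$ by the usual commutator estimate for transport terms. This gives $|\langle \mathcal{N}(Y), Y \rangle| \leq C E^{1/2} \mathcal{D}$. Moreover, $|\langle f, Y \rangle| \leq C E^{1/2}$. Therefore, as long as $E$ is small, solutions of (\ref{l1}) satisfy
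\begin{equation} \label{l8}
\frac{{\rm d} E}{{\rm d} t} \leq C E^{1/2} + \left\{ \begin{array}{ll}
C |t|^{-2N-1} \| Y(t, |t| \, \cdot) \|^2_{L^2(B_L)} & \mbox{for}\ -1/L \leq t < 0, \\[1mm]
0 & \mbox{for}\ t > 0. \end{array} \right.
\end{equation}

\subsection{Before the blow-up}

\begin{Lemma} \label{L5}
For every small $\delta > 0$, equation (\ref{l1}) has a $C^\infty$ solution on $[-\delta, 0) \times \Omega$ with $E \leq C \delta^{3/2}$.
\end{Lemma}

\Proof

\Step{1} Consider the equation $\partial_t Y = \mathcal{L} Y$ on $\R^3$, for $t < 0$, with the exact self-similar background. In the variables
\[
\tau = - \log |t|, \qquad Z(\tau, y) = Y(t, |t| y),
\]
it is autonomous: $\partial_\tau Z = \vc{L} Z$. Let $\mathcal{X}$ be the Hilbert space obtained by completing $C_c^\infty(\R^3)$ in the norm $E_{k-2,N+1}^{1/2}$ taken at $t = -1$. By homogeneity, $E_{k-2,N+1}(t) = |t|^{-2N-2} \| Z(\tau) \|^2_{\mathcal{X}}$. Thus (\ref{l3}) gives, for $\tau \geq 0$,
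\begin{equation} \label{l9}
\| Z(\tau) \|^2_{\mathcal{X}} \leq e^{-2(N+1) \tau} \| Z(0) \|^2_{\mathcal{X}} + C \int_0^\tau \| Z(s) \|^2_{L^2(B_L)} \ds .
\end{equation}

The equation generates a strongly continuous semigroup $S(\tau)$ on $\mathcal{X}$. Indeed, for data in $C_c^\infty$ one solves the linear problem on $\Omega$ dilated by (\ref{i8}), and lets the size of the torus tend to infinity. The bound (\ref{l4}) is invariant under this dilation and holds at every order. It yields the limit solution, its continuity in $\mathcal{X}$, and uniqueness.

Let $Z_n \to 0$ weakly in $\mathcal{X}$, with $\| Z_n \|_{\mathcal{X}} = 1$. Then $S(s) Z_n \to 0$ in $L^2(B_L)$ for each $s$, by Rellich's theorem. By (\ref{l9}) and dominated convergence, $\limsup_n \| S(\tau) Z_n \|_{\mathcal{X}} \leq e^{-(N+1)\tau}$. In a Hilbert space, this means that the essential norm of $S(\tau)$ is at most $e^{-(N+1)\tau}$. So the semigroup $e^{(N + 1/2) \tau} S(\tau)$ is quasi-compact.

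By the structure theorem for quasi-compact semigroups \cite[Theorem V.3.1]{EN}, there is a finite rank projection $\Pi$, commuting with $S(\tau)$, such that
\begin{equation} \label{l10}
\| S(\tau) (1 - \Pi) \| \leq C e^{-(N + 1/2) \tau},
\end{equation}
and all eigenvalues of $\vc{L}$ on $\Pi \mathcal{X}$ have real part at least $-(N + 1/2)$. We equip $\Pi \mathcal{X}$ with a Euclidean norm $|\cdot|$ in which
\begin{equation} \label{l11}
\vc{L} Z \cdot Z \geq - (N + 1) |Z|^2.
\end{equation}
By density, there is a linear map $a \mapsto h_a$ from $\Pi \mathcal{X}$ to $C_c^\infty(\R^3)$ such that $\Pi h_a = a$.

\Step{2} For $a \in \Pi \mathcal{X}$ with $|a| \leq \delta^{N + 3/2}$, let $Y$ be the smooth solution of (\ref{l1}) with
\[
Y(-\delta, x) = h_a(x/\delta).
\]
For small $\delta$, these data are supported in $\{ r < 1 \}$, and $E(-\delta) \leq C \delta^3$. Take $\chi_1 \in C_c^\infty(\{ r < 2 \})$ equal to one for $r \leq 1$, and set $Z(\tau, y) = (\chi_1 Y)(t, |t| y)$. We follow the solution as long as $t < 0$ and
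\begin{equation} \label{l12}
E \leq \delta, \qquad |\Pi Z| \leq |t|^{N + 3/2}.
\end{equation}

The function $\chi_1 Y$ solves the linear equation of Step 1 with the source $\chi_1 \mathcal{N}(Y) + [\chi_1, \mathcal{L}] Y$. The commutator is of first order and is supported in $\{ 1 \leq r \leq 2 \}$. Together with the second bound in (\ref{l7}), this shows that the source is bounded by $C E^{1/2}$ in the norm $E_{k-2,N+1}^{1/2}$. Therefore
\[
\partial_\tau Z = \vc{L} Z + \vc{g}, \qquad \| \vc{g} \|_{\mathcal{X}} \leq C |t|^{N+2}.
\]
By (\ref{l10}) and Duhamel's formula, $\| (1 - \Pi) Z \|_{\mathcal{X}} \leq C \delta |t|^{N + 1/2}$. By (\ref{l12}), the same bound holds for $\Pi Z$. Hence the last term in (\ref{l8}) is at most $C \delta^2$, and
\[
\frac{{\rm d} E}{{\rm d} t} \leq C \delta^{1/2}, \qquad E \leq C \delta^{3/2} < \delta .
\]
Thus the solution does not break down at a negative time while (\ref{l12}) holds, and only the second condition in (\ref{l12}) can fail.

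\Step{3} Whenever $|\Pi Z| = |t|^{N + 3/2}$, inequality (\ref{l11}) gives
\[
\frac{{\rm d}}{{\rm d} \tau} \Big( |t|^{-N - 3/2} |\Pi Z| \Big) \geq \frac12 - C \delta^{1/2} > 0.
\]
Suppose that, for every $a$, the solution leaves the region (\ref{l12}) at some negative time. By the last inequality, the exit time depends continuously on $a$, and it equals $-\delta$ if $|a| = \delta^{N+3/2}$. The value of $(\delta/|t|)^{N + 3/2} \Pi Z$ at the exit time then defines a continuous retraction of a finite-dimensional ball onto its boundary. This contradicts Brouwer's theorem. So (\ref{l12}) holds on $[-\delta, 0)$ for some $a$. If $\Pi = 0$, this step is not needed. \Qed

\subsection{After the blow-up}

Let $Y$ be the solution from Lemma \ref{L5}. As $N \geq 6$, the weights $\omega_0, \dots, \omega_4$ are bounded below. The bound on $E$ and equation (\ref{l1}) show that $Y$ is bounded in $W^{4,2}(\Omega)$, and $\partial_t Y$ in $W^{2,2}(\Omega)$. Hence $Y(t)$ converges in $C^2(\Omega)$, as $t \to 0-$, to a limit $Y(0)$. By Fatou's lemma, $E_{4,N}(0) \leq C \delta^{3/2}$.

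Fix $i \in \{1,2\}$ and the corresponding background. For $t_n \to 0+$, let $Y_n$ solve (\ref{l1}) for $t \geq t_n$, with
\[
Y_n(t_n) = Y(0).
\]
By Proposition \ref{P1} (b), the corresponding data for the Navier-Stokes-Fourier system belong to $W^{4,2}(\Omega)$. Since $\partial_t \omega_q \leq 0$ for $t \geq 0$ and $q \leq 4$, the energy of $Y_n$ at the time $t_n$ is at most $C \delta^{3/2}$. By (\ref{l8}), $Y_n$ exists on $[t_n, \delta]$ and satisfies $E \leq C \delta^{3/2}$ there, uniformly in $n$.

As before, $Y_n$ is bounded in $W^{4,2}(\Omega)$, and $\partial_t Y_n$ in $W^{2,2}(\Omega)$. By the Arzel\`a-Ascoli theorem, a subsequence converges to a solution of (\ref{l1}) on $(0, \delta]$ that attains the value $Y(0)$. Joining it to $Y$, we obtain $Y_i \in C([-\delta, \delta]; C^2(\Omega))$. By (\ref{l6}),
\begin{equation} \label{l13}
|Y_i| + \zeta |\Grad Y_i| + \zeta^2 |\Grad^2 Y_i| \leq C \delta^{3/4} \zeta^N .
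\end{equation}
The background is smooth across $t = 0$ for $x \neq 0$. So, by (\ref{l1}), $\partial_t Y_i$ is continuous outside the point $(0,0)$.

Let $\{ \vr_i, \vu_i, \vt_i \}$ be the trio corresponding to $Y_i$. It is a classical solution outside $(0,0)$, and (\ref{m2}) follows from (\ref{l13}) and Proposition \ref{P1} (a). The two trios coincide for $t \leq 0$ and are smooth for $t < 0$.

The self-similar solutions differ at some point $(1, y)$. By self-similarity, the values of $(\log \vr^i, \vu^i, \vt^i)$, $i = 1,2$, at $(t, ty)$ differ by a fixed non-zero vector for all $t > 0$. In view of (\ref{l13}), our two solutions are different at every $t \in (0, \delta]$ if $\delta$ is small.

It remains to check the balance laws across the singular point. By (\ref{m2}), all densities and fluxes in (\ref{i1} - \ref{i3}), (\ref{i6}), (\ref{i7}) are $O(\zeta^{-1} (1 + |\log \zeta|))$, and all source terms are $O(\zeta^{-2})$. Multiply a test function by a cut-off that vanishes for $\zeta \leq b$ and equals one for $\zeta \geq 2b$. As space-time has dimension four, the resulting error is $O(b^2 |\log b|)$, and it tends to zero with $b$. Hence all five equations hold in the sense of distributions. Moreover, $\Grad \vu_i$ and $\Grad \vt_i$ are bounded in $L^2(\Omega)$ uniformly in time. The total energy is continuous in time, and therefore constant by (\ref{i7}).

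After a shift of time, this proves Theorem \ref{T1}, with $T_* = \delta$ and $T = 2 \delta$.

\section{Concluding remarks}
\label{c}

Both solutions have density bounded below, bounded velocity, and temperature bounded above and below. Their entropy production is given by the classical formula. The cut-off argument at the end of Section \ref{l} applies to any further local balance law of classical solutions whose density and flux are $o(\zeta^{-3})$ and whose source is integrable. Imposing such laws, as equalities or as inequalities, cannot restore uniqueness. The theorem does not exclude a selection principle that compares different solutions with one another.

The whole of Section \ref{l} can be carried out in the class of flows invariant under the reflections in the three coordinate planes. The solutions then satisfy the complete slip and zero heat flux conditions on the boundary of the cube $(-4,4)^3$. Thus the theorem also holds in this bounded domain, with conservative boundary conditions.

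As the temperature stays in a compact interval, the transport coefficients may be changed freely outside that interval. The initial data are selected by finitely many conditions, and we make no claim that the phenomenon is generic.

Finally, the perfect gas law is essential for the scaling (\ref{i8}). The equation of state used in \cite{FN} contains a radiation term and a degenerate pressure of order $\vr^{5/3}$, and it is not covered by Theorem \ref{T1}. Our method does not decide whether smooth data can lead to non-uniqueness for that equation of state, or for a perfect gas with constant transport coefficients.

\end{document}
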